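# Generic analytic KAM tori are no more than doubly exponentially stable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Orbits starting near a Diophantine invariant torus with definite twist stay near it for a doubly exponential time. We prove that, in five or more degrees of freedom, this bound is attained by a generic real-analytic Hamiltonian, with the sharp arithmetic exponent. We also construct entire Hamiltonians with a Diophantine elliptic equilibrium of definite twist that is Lyapunov unstable in doubly exponential time.

## 1. Results

Let $\mathbb T^n=\mathbb R^n/2\pi\mathbb Z^n$ and $\mathcal D_\sigma=\{|\mathrm{Im}\,\theta|\le\sigma,\ |I|\le\sigma\}$, with Euclidean norms. A *polynomial* in $(\theta,I)$ is trigonometric in $\theta$ and algebraic in $I$. Fix $\sigma_0>0$, and let $\mathcal A$ be the closure of the real polynomials in the supremum norm on $\mathcal D_{\sigma_0}$.

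For non-resonant $\omega\in\mathbb R^n$, let $\mathcal U_\omega$ be the set of $H\in\mathcal A$ of the form
$$H=\omega\cdot I+O(|I|^2)$$
whose twist $Q$, the mean of $\partial_I^2H(\theta,0)$, is positive definite. This is a Baire space. Let $T_H(\rho,\rho')$ be the infimum of the durations of orbit segments going from $\{|I|\le\rho\}$ to $\{|I|\ge\rho'\}$.

### Previous results

If $|k\cdot\omega|\ge c|k|^{-\tau}$ for all integer $k\ne0$, then for small $\rho$
$$T_H(\rho,2\rho)\ge\exp\exp\big(c'\rho^{-1/(\tau+1)}\big).\tag{1}$$
This is due to Morbidelli and Giorgilli [MG]. See Bounemoura [Bo] and Bounemoura–Fayad–Niederman [BFN1, BFN2] for non-convex twists and for elliptic equilibria.

The best results in the opposite direction are the following.

* Fayad and Sauzin [FS] constructed Gevrey, non-analytic, examples of tori with doubly exponential escape time. Their exponent does not match (1). They ask [FS, §2] for analytic examples, for the optimal exponent, and whether such upper bounds are generic.
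* Fayad [Fay] and Farré–Fayad [FF] constructed unstable analytic equilibria and tori. Their twists are not definite.
* Fayad, Paradela, Saprykina and Seara [FPSS] proved that, for $n\ge5$, non-degenerate *integrable* analytic Hamiltonians can be approximated by ones with a Lyapunov unstable torus or equilibrium. Their theorems give no bound on the escape time.

Fayad and Krikorian [FK, Question 23] ask for a Diophantine elliptic equilibrium with positive definite twist that is no more than doubly exponentially stable, and whether this is generic.

### New results

**Theorem A.** *Let $n\ge5$, let $\omega$ be non-resonant, and let $\tau>0$ be such that $|k\cdot\omega|=O(|k|^{-\tau})$ along an infinite sequence of integer vectors. For every $H$ in a residual subset of $\mathcal U_\omega$ there is $C$ such that, for every $\delta\in(0,1)$,*
$$T_H(\rho,\rho^\delta)\le\exp\exp\big(C\rho^{-1/(\tau+1)}\big)$$
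*along a sequence $\rho\to0$.*

By Dirichlet's theorem, $\tau=n-1$ is always allowed. Together with (1) we obtain:

**Corollary.** *Let $n\ge5$, let $\omega$ be Diophantine, and let $\tau(\omega)$ be the infimum of its Diophantine exponents. For generic $H\in\mathcal U_\omega$,*
$$\liminf_{\rho\to0}\frac{\log\log\log T_H(\rho,2\rho)}{\log(1/\rho)}=\frac1{1+\tau(\omega)}.$$
*For almost every $\omega$ this equals $1/n$.*

This answers the three questions of [FS] for analytic tori with definite twist and $n\ge5$.

**Theorem B.** *Let $n\ge6$, and let $\omega$ be non-resonant with entries not all of one sign. There are $r_0>0$ and a real entire Hamiltonian on $\mathbb R^{2n}$ such that:*

* *the origin is an elliptic equilibrium with frequency $\omega$ and positive definite twist;*
* *along a sequence $r\to0$, some orbit goes from $\{|z|\le r\}$ to $\{|z|\ge r_0\}$ in time at most $\exp\exp(r^{-4})$.*

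This gives analytic examples for [FK, Question 23]. We do not prove the genericity part of that question for equilibria. Theorem A does not assert Lyapunov instability, and it leaves $n=3,4$ open.

### Method

The idea of [Bo], following [MG], is to apply two normal forms in succession: first Birkhoff's, then averaging along periodic flows in the manner of Lochak [Lo]. We use the same two steps to prove instability.

The first step, corrected by small counterterms, makes the system so nearly integrable that an added pendulum dominates. The remainder may still be vastly larger than any coupling we can add. The second step gives this remainder a circle symmetry, up to a doubly exponentially small error. We design a coupling that produces drift whatever the symmetric remainder is.

The pendulum and its coupling go back to Arnold [Ar]. Minimization with changing cohomology classes comes from Mather, Bessi and Bernard [Ma, Bes, Ber]. Bessi also used slow harmonics of high order. In Theorem B a conserved action serves as a parameter, as in [Fay, FPSS].

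## 2. A robust drift theorem

Fix $d\ge5$ and $M\ge1$. In §§2–4, constants depend only on $d$ and $M$, the parameter $A$ is large, and $o(1)$ refers to $A\to\infty$. We write $a\approx b$ if $a/b$ lies between two positive constants. For $\sigma\ge1$ put
$$Z=A^{1/1000},\qquad\eta=A^{-11/4},\qquad\mu=e^{-\sigma A}.$$
We make four assumptions.

**(H1)** The function $h\in C^\infty(\mathbb R^d)$ satisfies $M^{-1}\le h''\le M$ and $M^{-1}\le-\min h\le M$.

For $w\ne0$, let $c[w]$ be the point of $\{h=0\}$ where $\nabla h$ is a positive multiple of $w$. It is a bi-Lipschitz function of $w/|w|$, and $|\nabla h(c[w])|\approx1$.

**(H2)** $\Pi$ is a rational plane with orthonormal basis $u,v$. The lattice $\Pi\cap\mathbb Z^d$ has covolume $\Delta\le Z$. The space $\Pi^\perp$ has an orthogonal basis of integer vectors $k_0,\dots,k_{d-3}$ of length at most $Z$, with $k_0$ primitive.

Put $K=|k_0|$ and $\varphi=k_0\cdot\theta$. Fix $x_*\in(0,1]$ and consider the arc
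$$\mathcal C=\{c[u+xv]:0\le x\le x_*\}.$$
Let $\mathcal N$ be its complex $A^{-1/2}$-neighbourhood and $\mathcal N'$ its real $\frac12A^{-1/2}$-neighbourhood.

**(H3)** The function $h$ is holomorphic on $\mathcal N$, with $|h''|\le M$ there.

**(H4)** $e^{C_0\sigma K}\le Z$, where $C_0=C_0(d,M)\ge1$ is fixed in Lemma 4. In particular $\sigma,K\le\log A$.

**Theorem C.** *For large $A$ there is a real function*
$$W=W_0(\theta)+(k_0\cdot\nabla h(I))\,W_1(\theta)$$
*with the following properties.*

1. *$W_0$ and $W_1$ are trigonometric polynomials of degree $O(A)$, whose coefficients have absolute sum at most $A^4$. On $\mathbb T^d\times\mathcal N'$ we have $\|W\|_{C^2}\le A^7$. Where $\operatorname{dist}(\varphi,\frac\pi2+2\pi\mathbb Z)\ge A^{-0.9}$, the $C^2$ norm is $O(A^{-\infty})$.*

2. *Let $R$ be real-analytic with $|R|\le A^{-100}$ on $\{|\mathrm{Im}\,\theta|<C_0\sigma\}\times\mathcal N$. Let $\widetilde W$ be smooth on $\mathbb T^d\times\mathcal N'$, with*
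$$\|\widetilde W-W\|_{C^2}\le A^{-100},\qquad|\widetilde W|+|d\widetilde W|\le\mu^3\ \text{ where }\operatorname{dist}(\varphi,2\pi\mathbb Z)\le1/A.\tag2$$
*Then*
$$H=h-\eta^2(1-\cos\varphi)+R-\mu\widetilde W$$
*has a zero-energy orbit segment of duration at most $\mu^{-8}$ whose action stays within $O(1/A)$ of $\mathcal C$. It starts within $O(1/A)$ of $c[u]$ and ends within $O(1/A)$ of $c[u+x_*v]$.*

Note that $R$ may be polynomially small in $A$, while the coupling is exponentially small.

**How (2) will be checked.** Put $N_0=\lceil A/K\rceil$ and
$$B(\varphi)=1-(1-\sin^{2N_0}\varphi)^{200}.$$
Then (2) holds for every function of the form
$$\widetilde W=B(\varphi')W+E_1\sin^{2N_0}\varphi'+E_2,\tag3$$
provided the $C^2$ norms of $\varphi'-\varphi$, $E_1$, $E_2$ are at most $A^{-1}$, $A^{-110}$, $\mu^4$ respectively.

Indeed, within $A^{-0.9}$ of $\pi/2$ we have $1-\sin^{2N_0}\varphi'=O(A^{-0.8})$, so $\|1-B(\varphi')\|_{C^2}\le A^{-150}$ there. Elsewhere $W$ is negligible. For the second condition in (2), use $(2/A)^{2N_0-1}A^{O(1)}\le A^{-N_0}\le\mu^{1000}$, which follows from (H4).

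## 3. The coupling

### 3.1 A pattern

**Lemma 1.** *There are a real trigonometric polynomial $P(\psi_0,\dots,\psi_{d-2})=\sum_{j_0\ne0}P_je^{ij\cdot\psi}$, an open set $\mathcal O\subset\mathbb T^{d-1}$, and a smooth map $\Xi:\mathbb R^{d-1}\to\mathbb R^{d-1}$ such that:*

* *$\Xi-\mathrm{id}$ is periodic, and $\Xi$ is locally constant over $\mathcal O$;*
* *at any point outside $\mathcal O$, one can lower $P$ by at least $1$ by changing $\psi_0$ alone.*

*Proof.* For $0\le l\le d-2$ put $y_l=2\pi l/(d-1)$ and
$$E_l=\{\psi_0=y_l,\ \operatorname{dist}(\psi_i,y_l)\ge\pi/(d-1)\text{ for all }i\ge1\}.$$
Each of the $d-2$ coordinates $\psi_i$, $i\ge1$, excludes at most one of the $d-1$ values of $l$. So $E=\bigcup E_l$ meets every $\psi_0$-circle.

Let $\mathcal O$ be the $1/d$-neighbourhood of $E$ in the maximum metric. Its closure is a disjoint union of embedded boxes, so $\Xi$ exists by a partition of unity. Take a trigonometric polynomial within $1/2$ of $2d\operatorname{dist}(\cdot,E)$, and subtract its $\psi_0$-average to obtain $P$. ∎

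### 3.2 A path of frequencies

Put $\nu=k_1/|k_1|+A^{-0.9}k_2/|k_2|$. This is where $d\ge5$ is used. Let $D=1000\max\{|j|_1:P_j\ne0\}$.

**Lemma 2.** *There is a 1-Lipschitz function $Y:[0,1]\to(0,6/A]$ with the following property. Put $w(x)=u+xv+Y(x)\nu$. For each $x$ there is $q\in\Pi\cap\mathbb Z^d$ such that*
$$t_q:=q\cdot u\in[\tfrac13,ZA],\qquad|t_qw(x)-q|\le6/A.$$
*There are also integer vectors $m_0,\dots,m_{d-2}$, forming with $k_0$ a basis of $\mathbb R^d$, such that:*

* *(a) $m_0\cdot q\ne0$, and $m_i\cdot q=0$ for $i\ge1$;*
* *(b) $|m_i|=O(A)$, $\ |m_i\cdot w(x)|\le6ZA^{-1.9}$, and $|m_i\cdot h''(c[w(x)])k_0|\le MK^2$;*
* *(c) $m_0\cdot v\in[DA,2DA]$, $\ |m_0\cdot\nu|\le\frac1{20}m_0\cdot v$, and $|m_i\cdot v|,|m_i\cdot\nu|\le5A$ for $i\ge1$.*

*Proof. Farey points.* Write primitive vectors of $\Pi\cap\mathbb Z^d$ as $p=t_p(u+x_pv)$, and call $t_p>0$ the height. Let $\mathcal F_X$ be the set of slopes $x_p$ of height at most $X$. Put $X=\Delta A$.

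By Minkowski's theorem, every point of $[-2,2]$ is within $3/A$ of $\mathcal F_X$. Heights in this range are at least $1/3$. Distinct slopes of heights $t,t'$ differ by at least $\Delta/(tt')$. Consecutive slopes in $\mathcal F_X$ come from a lattice basis and satisfy $t+t'>X$. Their gap is therefore
$$\frac{\Delta}{tt'}\le\frac2{A\min(t,t')}.$$

Let $Y(x)$ be the distance from $x$ to the second nearest point of $\mathcal F_X$. It is 1-Lipschitz, and $Y\ge1/(2AX)$. Take a closed gap containing $x$, and let $q$ correspond to its endpoint of smaller height. Both $|x-x_q|$ and $Y$ are at most $2/(At_q)$. This proves the claims about $q$ and $Y$.

Now take a closed gap of $\mathcal F_{100X}$ containing $x$, and let $t_0$ be its smaller height. Its length is at most $1/(50At_0)$. We claim that $Y\ge1/(2At_0)$.

If $t_0>X$, this follows from $Y\ge1/(2AX)$. Otherwise that endpoint belongs to $\mathcal F_X$, and all other points of $\mathcal F_X$ are at least $1/(At_0)$ away from it, which again gives the claim.

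So this gap has length at most $Y/25$. One of its endpoints, $x_p$, differs from $x_q$.

*The harmonics.* For $p\in\Pi\cap\mathbb Z^d$, the form $\det(p,\cdot)/\Delta$ is integral on $\Pi\cap\mathbb Z^d$. It is therefore represented by some $m\in\mathbb Z^d$, and
$$m\cdot v=t_p/\Delta,\qquad m\cdot(u+xv)=(m\cdot v)(x-x_p).$$
Define $m_0$ in this way from a multiple of the vector $p$ just found, chosen so that $m_0\cdot v\in[DA,2DA]$. Define $m_1$ from $q$. Then
$$|m_0\cdot(u+xv)|\le(m_0\cdot v)Y/25,\qquad m_1\cdot v\le A,\qquad|m_1\cdot(u+xv)|\le4AY.$$

Reduce the $\Pi^\perp$-components of $m_0$ and $m_1$ to size $O(Z)$. Add a multiple of $k_1$ to reach $|m\cdot w|\le YZ$. Then add a multiple of $k_2$, of length $O(ZA^{0.9})$, to reach $|m\cdot w|\le YZA^{-0.9}$. Now $|m|=O(A)$ and $|m\cdot\nu|\le|m\cdot(u+xv)|/Y+1$, which gives (c) for these two vectors.

Let $m_2$ be $k_1$ corrected in the same way by a multiple of $k_2$. Let $m_i=k_{i-1}$ for $i\ge3$. Finally, add to each $m_i$ a multiple of $k_0$, of length $O(A)$, to obtain the last inequality in (b). This does not change the products with $q,v,\nu,w$. ∎

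### 3.3 Definition of $W$

Put $c(x)=c[w(x)]$ and $\Omega(x)=\nabla h(c(x))=\gamma(x)w(x)$. The factor $\gamma\approx1$ is Lipschitz, and $k_0\cdot\Omega=0$. Put
$$V(x)=\eta\sqrt{2k_0\cdot h''(c(x))k_0}\approx\eta K,\qquad\lambda_*(x)=2\eta^2/V(x).$$

Let $\ell=\eta A^{-0.05}$ and $x_a=a\ell$, for integers $0\le a\le x_*/\ell$. Apply Lemma 2 at $x_a$ to obtain $q_a$ and $m_{a,i}$. Put $\psi^a(\theta)=(m_{a,i}\cdot\theta)_i$.

For a harmonic $j$ of $P$, let $m=m_a^j=\sum_ij_im_{a,i}$. By (c), $|m\cdot v|\approx A$ and $|m\cdot\nu|\le|m\cdot v|/10$. Since $A\ell=A^{-1.8}$, (b) gives
$$m\cdot w(x)=(m\cdot v)(x-x_a)(1+\vartheta)+o(A\ell),\qquad|\vartheta|\le\tfrac1{10}.\tag4$$

Fix an even smooth function $\chi$, supported in $[-1,1]$ and equal to $1$ on $[-\frac34,\frac34]$. Set
$$g_\Lambda(\varphi)=\sum_{l\in\mathbb Z}\chi(l/\Lambda)e^{il(\varphi-\pi/2)},\qquad\Lambda_a^j=\frac{\gamma(x_a)\,|m_a^j\cdot v|\,\ell}{V(x_a)}\approx\frac{A^{0.95}}K,$$
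$$W=\sum_a\frac{V(x_a)+(-1)^ak_0\cdot\nabla h(I)}{4\pi}\sum_jP_j\,g_{\Lambda_a^j}(\varphi)\,e^{im_a^j\cdot\theta}.$$
There are $O(A^{2.8})$ indices $a$. By Poisson summation, $g_\Lambda$ is the periodization of $\Lambda\hat\chi(\Lambda(\varphi-\pi/2))$, where $\hat\chi$ is a Schwartz function. Part 1 of Theorem C follows.

The next lemma shows that one passage of the pendulum sees only one index $a$. Let $H_*=h-\eta^2(1-\cos\varphi)$ and $t_*=c_*/(\eta K)$, with $c_*$ a small constant.

**Lemma 3.** *Let $|x-x_a|\le\ell/2$. Let $z=(\theta,I)$ be an orbit of $H_*$ with*
$$\varphi(0)\equiv\tfrac\pi2+O(A^{-1.3}),\qquad I(0)=c(x)+(-1)^a\lambda_*(x)k_0+O(\eta A^{-1/2}).$$
*Then*
$$\int_{-t_*}^{t_*}W(z(t))\,dt=P(\psi^a(\theta(0)))+o(1).$$

*Proof.* We have $I(t)-I(0)\in\mathbb Rk_0$, and $h'''=O(A^{1/2})$ near $c(x)$. Conservation of energy makes $I$ a holomorphic function of $\varphi$ on a fixed disc about $\pi/2$, with
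$$\dot\varphi=k_0\cdot\nabla h(I)=(-1)^aV(x)\big(\sqrt{1-\cos\varphi}+o(1)\big).$$
Use $\varphi$ as the variable of integration. Inserting a fixed smooth cutoff equal to $1$ near $\pi/2$ changes the integral by $O(A^{-\infty})$.

Consider the term with $m=m_b^j$, and put $\Psi(\varphi)=m\cdot\theta$. By Taylor's formula and Lemma 2(b), on that disc
$$\dot\varphi\,\Psi'=m\cdot\nabla h(I)=\gamma(x)\,m\cdot w(x)+o\big(A(\ell+|x-x_b|)\big).\tag5$$

Suppose $|x-x_b|\ge C\ell$ with $C$ large. By (4) and (5), $|\Psi'|\approx A|x-x_b|/(\eta K)$ and $|\Psi'|\ge2\Lambda_b^j$. By Cauchy's estimates, each higher derivative of $\Psi$ is $O(|\Psi'|)$. Repeated integration by parts, applied to each harmonic of $g_\Lambda$, bounds the term by $O(A^{-\infty})$.

Boundedly many indices $b$ remain. For these, $V(x_b)/V(x)$ and $\gamma(x_b)/\gamma(x)$ tend to $1$, and $\Psi''=O(\Lambda)$, where $\Lambda=\Lambda_b^j$. Substituting $y=\Lambda(\varphi-\pi/2)$ and using Fourier inversion, we find that the term equals
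$$\frac{1+(-1)^{a+b}}2\,P_j\,e^{i\Psi(\pi/2)}\,\chi\big(\Psi'(\pi/2)/\Lambda\big)+o(1).$$
By (4) and (5), $|\Psi'(\pi/2)|/\Lambda$ is at most $0.55+o(1)$ if $b=a$, and at least $1.35-o(1)$ if $|b-a|\ge2$. So only $b=a$ contributes. For that index, $\Psi(\pi/2)=m\cdot\theta(0)+o(1)$. ∎

### 3.4 The circle symmetry

Let $H_1=H_*+R$.

**Lemma 4.** *If $C_0$ is large, then for each $a$ there is a Hamiltonian flow $S^s$ such that, for $|I-c(x_a)|\le A^{-2.5}$ and $|s|\le1$,*
$$S^s(\theta,I)=\big(\theta+2\pi sq_a+O(A^{-1.4}),\ I+O(A^{-3.4})\big),$$
*and $H_1\circ S^s-H_1=O(\mu^4)$ in $C^1$. The first derivatives of $S^s(\theta,I)$ in $(s,\theta,I)$ are at most $A^{O(1)}$.*

*Proof.* Put $t=t_{q_a}$, $\varrho=1/(tA)$ and $\varpi=\gamma(x_a)q_a/t$. The linear flow with frequency $\varpi$ has period $O(t)$. On the complex ball of radius $\varrho$ about $c(x_a)$, Lemma 2 gives $\nabla h-\varpi=O(\varrho)$. On the strip of width $C_0\sigma$, (H4) gives $|H_1-h|\le\varepsilon:=A^{-5.49}$.

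We perform $n_*=\lceil5\sigma A\rceil$ averaging steps. Each step loses $\delta_\theta=C_0\sigma/(2n_*)$ in the angles and $\delta_I=\varrho/(2n_*)$ in the actions.

At each step the Hamiltonian is $h+g+f$, where $g=O(\varepsilon)$ is invariant under the linear flow. Solve the homological equation for $f$ along that flow. The solution is $O(t\|f\|)$. Compose with its time-one map, and add the average of $f$ to $g$. By Cauchy's estimates the new remainder is at most
$$Ct\Big(\frac\varrho{\delta_\theta}+\frac\varepsilon{\delta_\theta\delta_I}\Big)\|f\|\le\Big(\frac{C'}{C_0}+A^{-0.4}\Big)\|f\|\le\frac{\|f\|}e.$$
The final remainder is thus at most $\mu^5$.

The composed map $\Phi$ moves angles by $O(t\varepsilon/\delta_I)\le A^{-1.4}$ and actions by $O(t\varepsilon/\delta_\theta)\le A^{-3.4}$. Let $S^s$ be the flow of $F=(2\pi q_a\cdot I)\circ\Phi^{-1}$. ∎

## 4. Proof of Theorem C

### 4.1 A system with one well

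Multiply $R-\mu\widetilde W$ by a cutoff in $I$, supported in $\mathcal N'$ and equal to $1$ within $\frac14A^{-1/2}$ of $\mathcal C$. The result $\hat R$ has $C^2$ norm at most $\beta:=A^{-98}$.

Call $[-3\pi/2,\pi/2]$ the *cell*, and its endpoints the *walls*. Fix a smooth $4\pi$-periodic function $U$ such that:

* $U=1-\cos\varphi$ on a neighbourhood of the cell;
* $U>0$ outside $4\pi\mathbb Z$;
* $U\ge C_*$ on $[\pi,2\pi]$, where $C_*$ is a large constant.

Let $\Gamma=\{\theta\in2\pi\mathbb Z^d:\varphi\in4\pi\mathbb Z\}$ and $\hat{\mathbb T}=\mathbb R^d/\Gamma$, a double cover of $\mathbb T^d$. On it, $\hat H=h-\eta^2U(\varphi)+\hat R$ is a Tonelli Hamiltonian. Its Lagrangian is $L=h^*(\dot\theta)+\eta^2U+O(\beta)$, where $h^*$ is the Legendre transform of $h$.

We use the weak KAM theorem [Fat, CIPP] in the following form. The function $\alpha(c)=\inf_f\max_\theta\hat H(\theta,c+df)$ is convex. For each $c$ there is a continuous function $f_c$ such that every curve satisfies
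$$\int_{t_0}^{t_1}\big(L-c\cdot\dot\theta+\alpha(c)\big)dt\ge f_c(\theta(t_1))-f_c(\theta(t_0)).\tag6$$
Along some complete orbit, equality holds on every interval. For $c$ near $\mathcal C$, applying (6) to straight segments of unit duration shows that $f_c$ has oscillation $O(1)$.

Clearly $\alpha\le h+\beta$ and $|\alpha-h|=O(\eta^2)$. Applying (6) to a line of velocity $\Omega(x)$ in $\{\varphi=0\}$ gives $\alpha(c)\ge(c-c(x))\cdot\Omega(x)-\beta$. Hence there is
$$\hat c(x)=c(x)+O(\beta)\,u\qquad\text{with}\qquad\alpha(\hat c(x))=0.$$
By convexity, the subgradients of $\alpha$ are $o(1)$-close to $\nabla h$. Since $u\cdot\Omega\approx1$, the map $\hat c$ is $O(1)$-Lipschitz.

Define the *excess* of a curve by
$$\mathcal E_x(\theta)=\int\big(h^*(\dot\theta)-c(x)\cdot\dot\theta+\eta^2U\big)dt\approx\int\big(|\dot\theta-\Omega(x)|^2+\eta^2U\big)dt.$$
On an interval of length $t$,
$$\int(L-\hat c(x)\cdot\dot\theta)\,dt=(1+O(\beta))\,\mathcal E_x(\theta)+O(\beta t).\tag7$$

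**Lemma 5.** *Let $T_1=A^{60}$. Consider an orbit segment of $\hat H$ of duration at least $10T_1$, with both endpoints on walls. Suppose that on each subinterval of length at most $3T_1$,*
$$\mathcal E_x(\theta)\le2\mathcal E_x(\theta')+A^{-37}\tag8$$
*for every curve $\theta'$ with the same endpoints in $\hat{\mathbb T}$.*

*Then $\varphi$ stays in the cell. It moves monotonically from the initial wall to the zone $|\varphi|\le A^{-2}$, stays in that zone, and then moves monotonically to the final wall. Each of the two transits lasts at most $A^5$. At all times, for some real $\lambda(t)$,*
$$I=c(x)+\lambda k_0+O(A^{-29}),\qquad h(c(x)+\lambda k_0)=\eta^2U(\varphi)+O(A^{-29}).\tag9$$

*Proof.* On an interval of length $T_1$, compare with a curve that reaches $\{\varphi=0\}$ in unit time, moves with velocity $\Omega$, and reaches the required endpoint in unit time. This gives $\mathcal E_x=O(1)$. So at some time in the interval, both $I-c(x)$ and $\hat H$ are $O(A^{-30})$. Since $\hat H$ is conserved and $\dot I\in\mathbb Rk_0+O(\beta)$, we obtain (9).

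By (9), outside the zone we have $|\dot\varphi|\approx\eta K\sqrt U$. The motion there consists of monotone runs, each lasting at most $A^5$. Any run other than the two described in the statement crosses $[\pi,2\pi]$. Since $|\dot\theta-\Omega|\ge|\dot\varphi|/K$, such a crossing has excess at least $c\sqrt{C_*}\,\eta/K$.

Suppose there is such a run. Enclose it in an interval of length between $T_1$ and $2T_1$ whose endpoints lie in the cell. Join each endpoint to $\{\varphi=0\}$ inside the cell, with velocity $\Omega\pm\eta k_0/K$. This costs $O(\eta/K)$, with a constant independent of $C_*$.

The subtorus $\{\varphi=0\}$ is connected because $k_0$ is primitive, and it has intrinsic diameter $O(K)$. So the two pieces can be joined inside it with velocity $\Omega+O(K/T_1)$, at cost $O(K^2/T_1)$. For large $C_*$ this contradicts (8). ∎

### 4.2 The variational problem

Put $\kappa=\mu^2$, $N=\lceil1/\kappa\rceil$ and $T=\mu^{-5}$. Take equally spaced points $x^0,\dots,x^N$ from $0$ to the last $x_a$, and put $\hat c_i=\hat c(x^i)$. Thus $\hat c_i-\hat c_{i-1}=O(\kappa)$.

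Choose $a(i)$ with $|x^i-x_{a(i)}|\le\ell/2$. Put $n_0=0$ and $n_i=n_{i-1}+(-1)^{a(i)}$. Let $\hat H_i$ and $L_i$ be obtained by replacing $U(\varphi)$ with $U(\varphi-2\pi n_i)$. They are translates of $\hat H$ and $L$ by vectors of $2\pi\mathbb Z^d$, so they have the same function $\alpha$.

For $1\le i\le N$, let
$$\Sigma_i=\{\varphi\equiv\tfrac\pi2+2\pi\min(n_{i-1},n_i)\bmod4\pi\}$$
be the wall between cells $i-1$ and $i$. Let $\Sigma_0$ and $\Sigma_{N+1}$ be walls of the first and last cells.

Define $\pi_i:\mathbb R^d\to\mathbb R^d$ by
$$\varphi\circ\pi_i=\varphi,\qquad\psi^{a(i)}\circ\pi_i=\Xi\circ\psi^{a(i)},$$
and put $\pi_0=\pi_{N+1}=\mathrm{id}$. Each $\pi_i-\mathrm{id}$ is periodic. By Cramer's rule its $C^1$ norm is at most $A^{O(1)}$.

Consider absolutely continuous curves $\theta$ in $\mathbb R^d$, with free times $t_0<\dots<t_{N+1}$ such that $\theta_i:=\theta(t_i)\in\Sigma_i$. With $\langle y\rangle=\sqrt{1+y^2}$, we minimize
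$$\begin{aligned}\mathcal J={}&\sum_{i=0}^N\int_{t_i}^{t_{i+1}}(L_i-\hat c_i\cdot\dot\theta)\,dt+\sum_{i=1}^N(\hat c_i-\hat c_{i-1})\cdot\big(\pi_i(\theta_i)-\theta_i\big)\\&+\kappa\sum_{i=0}^N\big\langle u\cdot(\pi_{i+1}(\theta_{i+1})-\pi_i(\theta_i))-T\big\rangle.\end{aligned}$$
Apart from the integrals of the $L_i$, this depends on an interior point $\theta_i$ only through $\pi_i(\theta_i)$, and with Lipschitz constant $O(\kappa)$.

**Existence.** By (6), each integral is at least $-C$. By (7) and Cauchy–Schwarz, a segment of duration $t$ whose integral is $O(N)$ has $u$-displacement
$$t\,u\cdot\Omega+O\big(\sqrt{Nt}+\sqrt\beta\,t\big).\tag{10}$$
In particular, the displacement along an orbit giving equality in (6) tends to infinity. Take pieces of such orbits with displacement $T$, and join them to the walls in unit time. This shows $\inf\mathcal J\le CN$.

Whenever $\mathcal J\le CN$, each integral and each term of the last sum is $O(N)$. Each displacement is then $T+O(\mu^{-4})$, and (10) gives $t_{i+1}-t_i\approx T$. Since $\mathcal J$ is invariant under $\Gamma$, Tonelli's direct method gives a minimizer. Its total duration is $O(NT)\le\mu^{-8}$.

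**The segments.** Each segment minimizes the action with fixed endpoints and free time. It is therefore a zero-energy orbit of $\hat H_i$.

Replace part of a segment by a curve with the same endpoints in $\hat{\mathbb T}$, and translate everything after it by the resulting vector of $\Gamma$. Besides that segment's integral, only its own term in the last sum changes. The change is at most $\kappa$ times the sum of the lengths of the two pieces. Together with (7), this proves (8).

So Lemma 5 applies to each segment. In particular, each segment is an orbit of the original Hamiltonian $H$, with $I=c(x^i)+O(\eta)$.

**The corners are small.** Varying $\theta_i$ in $\Sigma_i$ shows that the jump of momentum at $t_i$ is
$$I^+-I^-=\xi+\lambda k_0,\qquad|\xi|\le\kappa A^{O(1)},$$
and that we may take $\xi=0$ if $\psi^{a(i)}(\theta_i)\in\mathcal O$.

The two energies agree, so convexity gives
$$\dot\theta^-\cdot(I^+-I^-)\le0\le\dot\theta^+\cdot(I^+-I^-).$$
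By Lemma 5, both $\dot\varphi^\pm$ have sign $(-1)^{a(i)}$ and size $\approx\eta K$. Hence $|\lambda|\le C|\xi|/\eta$. The jump is thus at most $\kappa A^{O(1)}$, and it vanishes if $\psi^{a(i)}(\theta_i)\in\mathcal O$.

### 4.3 There are no corners

Suppose that $\psi^a(\theta_i)\notin\mathcal O$, where $a=a(i)$, and set $t_i=0$. By Lemmas 1 and 2(a), there is $s_0\in[0,1]$ such that both $s=s_0$ and $s=s_0-1$ satisfy
$$P(\psi^a(\theta_i+2\pi sq_a))\le P(\psi^a(\theta_i))-1.\tag{11}$$

Let $T'=\mu^{-2}$. On $[-T',T']$ let $z=(\theta,I)$ be the minimizer with its momentum. Remove the jump by a linear correction of $I$ on $[0,1]$. Then $z$ is Lipschitz, and it solves Hamilton's equations except for an error $\kappa A^{O(1)}$ on $[0,1]$.

Let $\zeta$ be the trapezoidal function equal to $1$ on $[-T'/2,T'/2]$ and to $0$ at $\pm T'$. Using Lemma 4, put
$$\tilde z(t)=(\tilde\theta,\tilde I)(t)=S^{s\zeta(t)}z(t).$$
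We compare the actions of $\tilde\theta$ and $\theta$ in three steps.

*(i) The symplectic term.* The flow $S^s$ preserves its Hamiltonian $F$. Stokes' formula on the surface $(s',t)\mapsto S^{s'\zeta(t)}z(t)$ gives
$$\int\tilde I\cdot d\tilde\theta-\int I\cdot d\theta=-s\int\zeta\,\frac d{dt}F(z(t))\,dt.$$
This is linear in $s$. Choose $s\in\{s_0,s_0-1\}$ so that it is at most $0$.

*(ii) The Hamiltonian term.* By Lemma 4,
$$\int\big(H(z)-H(\tilde z)\big)dt=\mu\int\big(\widetilde W(\tilde z)-\widetilde W(z)\big)dt+O(\mu^2).$$
We split the integral on the right into three ranges.

For $|t|\ge A^5$, both curves have $\varphi$ within $1/A$ of $2\pi\mathbb Z$. By (2), this range contributes $O(\mu^3T')=o(1)$.

For $t_*\le|t|\le A^5$, both curves have $\varphi$ at a fixed distance from $\frac\pi2+2\pi\mathbb Z$. This range also contributes $o(1)$.

For $|t|\le t_*$, both curves solve the equations of $H_*$ up to $O(\beta)$. Gronwall's inequality for $|\delta I|+\eta K|\delta\theta|$ shows that they stay within $A^{-90}$ of the $H_*$-orbits with the same initial points. By (9) and Lemma 4, these initial points satisfy the hypotheses of Lemma 3. Moreover $\psi^a(\tilde\theta(0))=\psi^a(\theta_i+2\pi sq_a)+O(A^{-0.4})$.

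Lemma 3 and (11) therefore give
$$\int\big(H(z)-H(\tilde z)\big)dt\le-\mu(1-o(1)).$$

*(iii) Return to the Lagrangian.* By Lemma 4 and (2), the defect $|\dot{\tilde z}-X_H(\tilde z)|$ is at most $\mu A^{O(1)}$ for $|t|\le A^5$, and at most $\mu^2A^{O(1)}$ elsewhere. The integral of its square is at most $\mu^2A^{O(1)}$. Uniform convexity gives
$$0\le L_i(\theta,\dot\theta)-\big(I\cdot\dot\theta-\hat H_i(\theta,I)\big)\le C|\dot\theta-\partial_I\hat H_i|^2.$$

The curve $\tilde\theta$ meets $\Sigma_i$ at a time $o(t_*)$, which we take as the new $t_i$. On either side it stays within $o(1)$ of the appropriate cell, where the modified Hamiltonians agree with $H$. Apply the upper bound above to $\tilde z$ and the lower bound to $z$. By (i) and (ii), the Lagrangian action decreases by at least $\mu/2$.

All other terms of $\mathcal J$ change by at most $\kappa A^{O(1)}=o(\mu)$. This contradicts minimality.

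Hence all the jumps vanish, and the minimizer is a single orbit of $H$. It has the properties stated in Theorem C. ∎

## 5. Proof of Theorem A

Cover $\mathcal U_\omega$ by countably many open sets on which $Q$ and $Q^{-1}$ are bounded, and work in one of them. Fix $\delta\in(0,1)$.

After dividing by common factors, there are primitive vectors $k_0$, with $K=|k_0|$ arbitrarily large, such that $|k_0\cdot\omega|=O(K^{-\tau})$. Put $\rho=K^{-\tau-1}$.

**Claim.** *Let $H_0$ be a polynomial in this open set. As $K\to\infty$, there are Hamiltonians in $\mathcal U_\omega$ converging to $H_0$ that have an orbit from $|I|<C\rho$ to $|I|>cK^{-\delta}$ of duration less than $\exp\exp(CK)$. The constants $c,C$ do not depend on $H_0$ or $\delta$.*

Having such an orbit is an open condition, and polynomials are dense. So, for each $j$, having such an orbit for some $K\ge j$ is an open dense condition. Intersecting over $j$ and rational $\delta$ proves Theorem A. It remains to prove the Claim.

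### 5.1 The plane

The lattice $\mathbb Z^n\cap k_0^\perp$ contains $n-1$ independent vectors of length $O(K)$. So it contains a vector $q_1$ of length $O(K/\rho)$ whose direction $u$ is within $O(\rho)$ of the direction of $\omega$.

Since $k_0$ is primitive, no integer $k$ with $0<|k|<K$ is parallel to $k_0$. By avoiding $O(K^n)$ proper subspaces, choose $q_2$ in the same lattice, independent of $q_1$ and of length $K^{O(1)}$, such that $k\cdot q_2\ne0$ for all these $k$.

Let $\Pi=\operatorname{span}(q_1,q_2)$. Its covolume is $K^{O(1)}$. Successive cross products give vectors $k_1,\dots,k_{n-3}$ as in (H2), of length $K^{O(1)}$. Moreover
$$|k\cdot u|+|k\cdot v|\ge K^{-O(1)}\qquad(0<|k|<K).\tag{12}$$

For a function $h(I)$ define
$$\mathsf x[h]=\frac{v\cdot\nabla h}{u\cdot\nabla h},\qquad\mathsf y[h]=\Big(\Big(\frac{k_i\cdot\nabla h}{|k_i|\,u\cdot\nabla h}\Big)_{0\le i\le n-3},\ h-\rho\Big).$$
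The arc $\mathcal C$ associated with $h-\rho$ lies in $\{\mathsf y[h]=0\}$.

### 5.2 A normal form with counterterms

Put $r=K^{-\delta/202}$.

**Lemma 6.** *Fix $\sigma_1\ge\sigma_0+5$ and $p\ge1$. For large $K$ there are real-analytic functions $g(\theta,I)$, $h(I)$ and a real-analytic symplectic map $\Phi$ with the following properties. We have $|g|\le K^{-p}$ on $\mathcal D_{\sigma_0+1}$. For $|\mathrm{Im}\,\theta|<\sigma_1$ and $|I|<cr$,*
$$h=\omega\cdot I+\tfrac12QI\cdot I+O(|I|^3+K^{-p}),\qquad\Phi=\big(\theta+o(1),\ I+O(|I|^2+K^{-p})\big).$$
*If moreover $|\mathrm{Im}\,\theta|\le\sigma_1/2$, then*
$$|(H_0+g)\circ\Phi-h|\le|\mathsf y[h]|^{202}+e^{-\sigma_1K/4}.\tag{13}$$

*Proof.* In this proof, the exponent in $K^C$ depends only on $n$ and $\tau$. Other constants may depend on $H_0,\sigma_1,\delta,p$, and are absorbed by taking $K$ large. Put $\varepsilon=K^{-p'}$, with $p'$ large compared with $p$ and with these exponents.

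*Birkhoff normal form.* Since $H_0$ is a polynomial and $\omega$ is non-resonant, $H_0$ can be normalized to any finite order. We obtain a polynomial $h_0(I)$ and a symplectic map $\Phi_0=(\theta+O(|I|),\,I+O(|I|^2))$. This map and its inverse are defined on the strip of width $\sigma_1+4$, over a ball $|I|<r_1$ independent of $K$. Choose the order so that $|H_0\circ\Phi_0-h_0|\le\varepsilon$ for $|I|=O(r)$.

Since $Q>0$, the functions $(x,y)=(\mathsf x[h_0],\mathsf y[h_0])$ are uniformly non-degenerate coordinates near $I=0$. At $I=0$ they are $O(\rho)$. For $0\le j\le K$ let
$$\mathcal B_j=\{|\mathrm{Im}\,\theta|<\sigma_1+1-j/K,\quad|x|,|y_i|<(2-j/K)r\}.$$

*Division.* Let $0<|k|<K$. Every bounded holomorphic function $f$ on one of these polydiscs can be written as
$$f=(k\cdot\nabla h_0)\,G+\sum_{|l|<202}b_l\,y^l+\sum_{|l|=202}y^lF_l,\tag{14}$$
where the $b_l$ are constants. After a loss $cr/K$ of radius, $G$, $b_l$ and $F_l$ are bounded by $K^C\|f\|$.

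To see this, note that $k\cdot\nabla h_0$ is a unit times $k\cdot u+(k\cdot v)x+l_k(y)$, with $l_k$ linear of norm at most $K$. First divide a function of $x$ alone by $k\cdot u+(k\cdot v)x$, using three concentric discs whose radii differ by a small multiple of $r/K$.

* If the root lies in the middle disc, subtract the value at the root. The maximum principle and (12) bound the quotient.
* Otherwise, (12) bounds the divisor below by $K^{-C}$ on the smallest disc.

Apply this successively to the Taylor coefficients in $y$ of degrees $0,\dots,201$, moving the contribution of $l_k(y)$ to the next degree. This gives (14).

*Global substitutes.* For $|l|<202$, let $t_{k,l}$ be the Taylor polynomial in $I$ of $(y^le^{ik\cdot\theta})\circ\Phi_0^{-1}$, of degree $D_0+\lfloor c_1|k|\rfloor$. If $c_1>0$ is small, Cauchy's estimates on $|I|<r_1$ give $t_{k,l}=O(e^{(\sigma_0+3)|k|})$ on $\mathcal D_{\sigma_0+1}$. If $D_0$ is large, then for large $K$, on $\mathcal B_0$,
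$$|t_{k,l}\circ\Phi_0-y^le^{ik\cdot\theta}|\le O(r/r_1)^{D_0+c_1|k|}\,e^{(\sigma_1+3)|k|}\le\varepsilon.\tag{15}$$

*Iteration.* We construct inductively, on $\mathcal B_j$, a decomposition
$$(H_0+g)\circ\Phi_0\circ\Phi_1=h+\sum_{|l|=202}\mathsf y[h]^lR_l+R_\infty+f,\qquad\|f\|\le\varepsilon K^{-j}.$$
Here $R_\infty$ contains only harmonics $|k|\ge K$. The quantities $h-h_0$, $R_l$, $R_\infty$ and $\Phi_1-\mathrm{id}$ are bounded by $K^C\varepsilon$, and so is $g$ on $\mathcal D_{\sigma_0+1}$. For $j=0$ all five vanish.

For the inductive step, apply (14) to the Fourier coefficients $f_k$ with $0<|k|<K$, making conjugate choices for $\pm k$. Then:

1. add the mean of $f$ to $h$, and its harmonics $|k|\ge K$ to $R_\infty$;
2. add $\sum_kF_{k,l}e^{ik\cdot\theta}$ to $R_l$;
3. subtract $\sum_{k,l}b_{k,l}t_{k,l}$ from $g$;
4. compose with the time-one map of $i\sum_kG_ke^{ik\cdot\theta}$, which cancels $\sum_k(k\cdot\nabla h_0)G_ke^{ik\cdot\theta}$ to first order.

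Each increment is at most $K^C\|f\|$. For $g$ this uses $|b_{k,l}|\le K^C\|f\|e^{-\sigma_1|k|}$.

The new error has four sources:

* the second-order Taylor remainder of $h_0$ under the time-one map;
* the change, under that map, of all terms other than $h_0$;
* replacing $\mathsf y[h_0]$ and the old $\mathsf y[h]$ by the new $\mathsf y[h]$;
* the error (15), and the composition of the counterterm with $\Phi_1$.

By Cauchy's estimates, each is bounded by a product of a factor $K^C\|f\|$ and a factor $K^C\varepsilon$. The new error is therefore at most $\|f\|/K$, and the increments sum geometrically.

Stop at $j=\lfloor K\rfloor$ and put $\Phi=\Phi_0\circ\Phi_1$. On the strip of width $\sigma_1/2$, both $R_\infty$ and $f$ are $o(e^{-\sigma_1K/4})$. This proves (13). ∎

### 5.3 Adding the pendulum and the coupling

Extend $h$ to $\mathbb R^n$ by cutting off, at scale $r$, its difference from $\omega\cdot I+\frac12QI\cdot I$. Then $h-\rho$ satisfies (H1), with $M$ depending only on $\omega$ and the bounds for $Q$. Take
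$$d=n,\qquad x_*=r^{202}=K^{-\delta},\qquad A=e^{1000C_0\sigma K},\qquad\sigma_1=10^6C_0\sigma,$$
and $p=3\tau+4$. Conditions (H2)–(H4) hold for large $K$.

By Theorem C(1), $|BW|\le e^{C_1A}$ on the strip of width $\sigma_0+2$, where $C_1$ does not depend on $\sigma$. Fix $\sigma=4C_1+\sigma_0+5$. On $\mathcal N$, the right side of (13) is $O(A^{-101})$.

We now transfer functions from the normal form coordinates to the original domain. Given $F$ and $X\ge K$, let $F^\sharp$ be the Taylor polynomial in $I$ of $F\circ\Phi^{-1}$, of degree $\lfloor X/\log(C/r)\rfloor$ with $C$ large. The function $F\circ\Phi^{-1}$ is holomorphic on a ball of radius $\approx r$, while $\mathcal N$ lies in a ball of radius $O(r^{202})$.

Write $\|F\|_b$ for the supremum of $|F|$ on the strip of width $b$ over the larger ball. For $b\le C_0\sigma$, Cauchy's estimates give
$$\sup_{\mathcal D_{\sigma_0+1}}|F^\sharp|\le Ce^X\|F\|_{\sigma_0+2},\qquad\sup_{\{|\mathrm{Im}\,\theta|<b\}\times\mathcal N}|F^\sharp\circ\Phi-F|\le e^{-200X}\|F\|_{b+1}.$$

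Apply this twice.

* For $F_1=\eta^2(1-\cos\varphi)$ take $X=\log A$. The two bounds are at most $A^{-4}$ and $A^{-200}$.
* For $F_2=\mu BW$ take $X=\sigma A/2$ and $b=1$. The two bounds are at most $C\mu^{1/4}$ and $\mu^{100}$.

Put $H'=H_0+g-F_1^\sharp-F_2^\sharp$. Then $|H'-H_0|\le\rho^3$ on $\mathcal D_{\sigma_0+1}$. By (3), Theorem C applies to $H'\circ\Phi-\rho$. So $H'$ has an orbit of energy $\rho$ from $|I|=O(\rho)$ to $|I|\ge cK^{-\delta}$, of duration at most $e^{8\sigma A}$.

It remains to restore the invariant torus. Let $G$ be the Taylor polynomial of degree one in $I$ of $(H_0-\rho)/(H'-\rho)$. Then $G=1+O(\rho)$. Put
$$H''=\rho+G\,(H'-\rho).$$
We have $H''-H_0=O(|I|^2)$, and $H''\to H_0$ on a neighbourhood of $\mathcal D_{\sigma_0}$. Hence $H''\in\mathcal U_\omega$. On the energy level $\rho$, the Hamiltonians $H''$ and $H'$ have the same orbits, and time changes by a factor $1+o(1)$. This proves the Claim and Theorem A. ∎

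## 6. Proof of Theorem B

Permute the coordinates so that $\omega_1\omega_2>0$ and $\omega_3>0>\omega_4$. Use symplectic polar coordinates $z_j=\sqrt{2I_j}\,e^{i\theta_j}$. For an integer vector $k$, there is a monomial $z^{[k]}$ in $z,\bar z$ such that
$$e^{ik\cdot\theta}=z^{[k]}\prod_j(2I_j)^{-|k_j|/2}.\tag{16}$$

Put
$$J=I_3+\frac{\omega_4}{\omega_3}I_4+\frac{I_4^2}2,\qquad h=\omega_3J+\frac{J^2}2+\sum_{j\ne3,4}\Big(\omega_jI_j+\frac{I_j^2}2\Big).$$
Then $\nabla h(0)=\omega$ and $h''(0)>0$. Consider the affine Fréchet space of Hamiltonians
$$h+I_n^3f(z_1,z_2)+I_n^{110}g(z_1,\dots,z_{n-1}),$$
where $f,g$ are real entire functions of the real and imaginary parts of their arguments. All of them have the required frequency and twist, and all conserve $I_n$.

By Baire's theorem, it suffices to start from polynomials $f,g$ and to produce the required orbit, for arbitrarily small $r$, by perturbations tending to zero on compact complex sets.

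**The arc.** Continued fractions give primitive vectors $k_0$, supported on the first two coordinates, with $|k_0\cdot\omega|=O(1/K)$ and $K=|k_0|\to\infty$. The two non-zero entries of $k_0$ have opposite signs and size $\approx K$. Put
$$\rho=K^{-2},\qquad\sigma=K^{2.2},\qquad A=\exp(K^{3.3}).$$
Fix $I_n=1/A$. This leaves $d=n-1\ge5$ degrees of freedom, and (H4) holds.

Because of the opposite signs, there is $I^*\in[\rho,C\rho]^d$ with $k_0\cdot\nabla h(I^*)=0$. Moving it by $O(K^{-3})$, we may also arrange that $K^4\nabla h(I^*)\in\mathbb Z^d$. Let $\Pi$ be spanned by this vector and the fourth coordinate vector $e_4$, and let $u$ be the direction of $\nabla h(I^*)$. Then (H2) holds.

Starting from $I^*$, increase $I_4$ to a small fixed value, keeping $J$ and the $I_j$ with $j\ne3,4$ constant. Then $h$ is constant, and $\nabla h$ changes only along $e_4$. So this is an arc $\mathcal C$ as in §2. Since $\omega_4/\omega_3<0$, the action $I_3$ increases along it. Thus all actions on $\mathcal C$ lie in $[\rho,1/4]$.

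**The old perturbation.** Work on the strip of width $C_0\sigma+3$, with $I_1,I_2$ in discs of radius $\approx\rho$ about $I_1^*,I_2^*$. There $f$, $g$ and $e^{\pm i\varphi}$ are at most $A^{o(1)}$.

Normalize $h+A^{-3}f$ to order $40$ in the parameter $A^{-3}$. Only finitely many harmonics occur, independently of $K$, so the divisors are bounded below. We obtain a symplectic map $\Phi$, acting on the first two degrees of freedom, with $|\Phi-\mathrm{id}|\le A^{-3+o(1)}$. It transforms the whole Hamiltonian into
$$\tilde h+O(A^{-109}).$$
The difference $\tilde h-h$ depends only on $I_1,I_2$ and is at most $A^{-3+o(1)}$.

Shift $I_1^*,I_2^*$ by at most $A^{-3+o(1)}$ to restore their frequencies. This gives the corresponding arc for $\tilde h$, on which $I_1,I_2$ are still constant. Subtract the energy of the arc from $\tilde h$. Extend $\tilde h$ to $\mathbb R^d$ by cutting off $\tilde h-h$ at scale $\rho$, and the terms of $h$ of degree at least three at a small fixed scale. Then (H1) and (H3) hold with $M$ independent of $K$.

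**The pendulum.** Expand $\eta^2(1-\cos\varphi)\circ\Phi^{-1}$ to order $40$ in $A^{-3}$. The result is a trigonometric polynomial in $\theta_1,\theta_2$ of degree $K+O(1)$. Rewrite it using (16). Replace the coefficient of each $z^{[k]}$ by its Taylor polynomial of degree $220$ at $(I_1^*,I_2^*)$.

We obtain a real polynomial $F(z_1,z_2)$ such that
$$|F\circ\Phi-\eta^2(1-\cos\varphi)|\le A^{-105}\quad\text{on }\{|\mathrm{Im}\,\theta|<C_0\sigma\}\times\mathcal N.$$
On each compact set, $|F|\le A^{-5.5+o(1)}$. Subtract $(AI_n)^3F$ from the Hamiltonian. This perturbation tends to zero.

**The coupling.** Let $W$ be given by Theorem C for $\tilde h$. Since $B$ is divisible by $\sin^{2N_0}\varphi$, we can write
$$B(\varphi)\,(W\circ\Phi^{-1})=(\mathrm{Im}\,z^{[k_0]})^{2N_0}\,G(\theta,I).$$
The function $G$ is holomorphic and bounded by $e^{CA\log K}$ on the domain
$$|\mathrm{Im}\,\theta|<1,\qquad|I_j-I_j^*|<c\rho\ \ (j=1,2),\qquad|I_j-1|<1-\rho/4\ \ (j\ge3).$$

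Discard the harmonics of $G$ with $|k|>AK^{0.05}$, and rewrite the others using (16). The resulting coefficients are bounded by $\exp(CAK^{0.05}\log K)$. Replace each by its Taylor polynomial of degree $\lceil AK^{2.1}\rceil$ in each action, at the centres of the discs above.

Near $\mathcal N'$, these Taylor series converge with ratio at most $1-\rho/4$. Truncation therefore gains a factor $\exp(-AK^{0.1}/4)$. We obtain a real polynomial $G^\sharp$ in $z,\bar z$ with
$$\|G^\sharp-G\|_{C^2}\le e^{-A}\quad\text{near }\mathbb T^d\times\mathcal N'.$$
On each compact set, $|G^\sharp|\le\exp(CAK^{2.1}\log K)$. Subtract
$$\mu\,(AI_n)^{110}\,(\mathrm{Im}\,z^{[k_0]})^{2N_0}\,G^\sharp$$
from the Hamiltonian. Since $\mu=\exp(-AK^{2.2})$, this perturbation also tends to zero.

**Conclusion.** On $I_n=1/A$, the new Hamiltonian composed with $\Phi$ has the form required by Theorem C. Its coupling has the form (3), with $\varphi'=\varphi\circ\Phi$.

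We obtain an orbit that starts in $|z|<r:=C/K$ and reaches $|z|>r_0$, where $r_0$ depends only on $\omega$. For large $K$, its duration is at most
$$e^{8\sigma A}\le\exp\exp(2K^{3.3})<\exp\exp(r^{-4}).$$
This proves Theorem B. ∎

## References

[Ar] V. I. Arnold, Instability of dynamical systems with several degrees of freedom, *Soviet Math. Dokl.* 5 (1964).

[Ber] P. Bernard, The dynamics of pseudographs in convex Hamiltonian systems, *J. Amer. Math. Soc.* 21 (2008).

[Bes] U. Bessi, An approach to Arnold's diffusion through the calculus of variations, *Nonlinear Anal.* 26 (1996); Arnold's example with three rotators, *Nonlinearity* 10 (1997).

[Bo] A. Bounemoura, Generic super-exponential stability of invariant tori in Hamiltonian systems, *Ergodic Theory Dynam. Systems* 31 (2011).

[BFN1] A. Bounemoura, B. Fayad, L. Niederman, Double exponential stability of quasi-periodic motion in Hamiltonian systems, arXiv:1601.01783.

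[BFN2] A. Bounemoura, B. Fayad, L. Niederman, Double exponential stability for generic real-analytic elliptic equilibrium points, arXiv:1509.00285.

[CIPP] G. Contreras, R. Iturriaga, G. P. Paternain, M. Paternain, Lagrangian graphs, minimizing measures and Mañé's critical values, *Geom. Funct. Anal.* 8 (1998).

[FF] G. Farré, B. Fayad, Instabilities for analytic quasi-periodic invariant tori, arXiv:1912.01575.

[Fat] A. Fathi, Théorème KAM faible et théorie de Mather sur les systèmes lagrangiens, *C. R. Acad. Sci. Paris* 324 (1997).

[Fay] B. Fayad, Lyapunov unstable elliptic equilibria, arXiv:1809.09059.

[FK] B. Fayad, R. Krikorian, Some questions around quasi-periodic dynamics, *Proc. ICM 2018*, arXiv:1809.10375.

[FPSS] B. Fayad, J. Paradela, M. Saprykina, T. M. Seara, On the density of Lyapunov unstable elliptic equilibria, arXiv:2609.03722.

[FS] B. Fayad, D. Sauzin, KAM tori are no more than sticky, arXiv:1812.04163.

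[Lo] P. Lochak, Canonical perturbation theory via simultaneous approximation, *Russian Math. Surveys* 47 (1992).

[Ma] J. Mather, Variational construction of connecting orbits, *Ann. Inst. Fourier* 43 (1993).

[MG] A. Morbidelli, A. Giorgilli, Superexponential stability of KAM tori, *J. Stat. Phys.* 78 (1995).
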